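\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\db}{\overline\partial}
\newcommand{\bj}{\mathbf j}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Uniqueness and nonuniqueness in the inverse conductivity problem for complex-valued conductivities in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bounded complex conductivities with uniformly positive real part in the plane. Those with half a derivative in $L^4$, in the sense of the Besov space $B^{1/2}_{4,2}$, are determined by their Dirichlet-to-Neumann maps. This covers $W^{1,2}$ and $C^\alpha$, $\alpha>1/2$. The exponent $1/2$ is sharp: we construct distinct conductivities that belong to $B^s_{4,2}$ for all $s<1/2$ and have the same Dirichlet-to-Neumann map. In particular, the Astala--P\"aiv\"arinta theorem fails for complex conductivities.
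\end{abstract}

\textbf{Key words:} inverse conductivity problem, complex conductivity, quadratic phase, unique continuation, nonuniqueness.

\section{Introduction}

Let $\cO\subset\mathbb R^2$ be a bounded Lipschitz domain. By a {\it conductivity} we mean a complex-valued function $\gamma\in L^\infty(\cO)$ with $\operatorname{ess\,inf}\Re\gamma>0$. The inverse conductivity problem asks whether $\gamma$ can be found from the boundary voltages and currents of the solutions of
\begin{equation}\label{cond}
\dv(\gamma\nabla u)=0\quad\text{in }\cO.
\end{equation}
Complex values arise in impedance tomography with alternating currents, where $\Im\gamma$ is the product of the frequency and the permittivity.

For real $\gamma$, uniqueness was proved by Nachman \cite{na} in $W^{2,p}$, $p>1$, by Brown and Uhlmann \cite{bu} in $W^{1,p}$, $p>2$, and by Astala and P\"aiv\"arinta \cite{ap} with no smoothness at all. Nachman, Regev and Tataru \cite{nrt} treated unbounded conductivities with $\log\gamma\in\dot H^1$.

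Less is known for complex $\gamma$. Francini \cite{fr} assumed a small imaginary part, Lakshtanov and Vainberg \cite{lv} reconstructed generic once differentiable conductivities, and Pombo \cite{po} allowed small jumps under a geometric condition. Bukhgeim's quadratic phases \cite{bukh} solved the problem for complex Schr\"odinger potentials. Uniqueness for such potentials is now known in $L^p$ for all $p>1$, by C\^arstea and Wang \cite{cw} and by Feizmohammadi \cite{fe}; this corresponds to $\gamma\in W^{2,p}$. Lakshtanov, Tejero and Vainberg \cite{ltv} proved uniqueness for all complex Lipschitz conductivities. We know of no general uniqueness theorem beyond these two classes, and of no planar counterexample. In dimension three, a recent preprint of OpenAI \cite{oai} gives distinct bounded real conductivities with the same boundary data. Chen, Jiang, Liu and Tao \cite{cjlt} obtain such examples in $W^{s,p}$, $sp<1/2$, in all dimensions $n\ge3$, along with uniqueness theorems for real conductivities in those dimensions.

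We find the exact number of derivatives in $L^4$ that the complex planar problem requires. Put $\omega_p(f,t)=\sup_{|\xi|\le t}\|f(\cdot+\xi)-f\|_{L^p}$. For $0<s<1$, the space $B^s_{4,2}(\mathbb R^2)$ consists of the $f\in L^4$ with $\int_0^1t^{-2s-1}\omega_4(f,t)^2dt<\infty$, and $B^s_{4,2}(\cO)$ consists of their restrictions.

\begin{theorem}\label{uniq}
If $\gamma_1,\gamma_2\in B^{1/2}_{4,2}(\cO)$ are conductivities and $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{theorem}

\begin{theorem}\label{nonuniq}
In every $\cO$ there are pairwise distinct conductivities $\gamma_\beta$, $\beta\in\C$, $|\beta|<1$, which equal one near $\partial\cO$ and all have the same Dirichlet-to-Neumann map. They belong to $B^s_{4,2}(\cO)$ for all $s<1/2$, and to $W^{s,p}(\cO)$ whenever $1\le p<\infty$ and $0<s<\min(1/2,2/p)$.
\end{theorem}

Here the Dirichlet-to-Neumann map $\Lambda_\gamma:H^{1/2}(\partial\cO)\to H^{-1/2}(\partial\cO)$ is given by the bilinear formula
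\[
\langle\Lambda_\gamma(u|_{\partial\cO}),\varphi|_{\partial\cO}\rangle=\int_\cO\gamma\nabla u\cdot\nabla\varphi,\qquad\varphi\in H^1(\cO),
\]
where $u\in H^1(\cO)$ solves (\ref{cond}).

Thus {\it uniqueness holds for conductivities in $B^s_{4,2}$ if and only if $s\ge1/2$}. By the standard embeddings, Theorem \ref{uniq} covers conductivities in $W^{1,2}$, in $C^\alpha$ with $\alpha>1/2$, and in $W^{s,p}$ with $s>\max(1/2,2/p)$. In particular it covers both general classes mentioned above. We do not determine the threshold on the scales $W^{s,p}$ with $p\ne4$, and we do not decide whether continuous counterexamples exist.

Section \ref{steps} describes the two constructions and states the lemmas, which are proved in Section \ref{proofs}. The proofs of the two theorems are independent of each other.

\section{Main steps}\label{steps}

We identify $\mathbb R^2$ with $\C$ and write $\partial=\frac12(\partial_x-i\partial_y)$. Integrals are taken with respect to area unless a measure is shown.

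\subsection{Reduction to a first order system}

Let $\gamma$ be one of the conductivities in Theorem \ref{uniq}, or its complex conjugate. Choose a compact convex subset of the open right half-plane that contains $1$ and the values of $\gamma$. Take an extension of $\gamma$ to the plane, cut it off to $1$ far away, and compose it with the nearest point projection onto this set. The projection is Lipschitz, so $h=\frac12\log\gamma$ becomes a bounded, compactly supported element of $B^{1/2}_{4,2}(\C)$ with $\sup|\Im h|<\pi/4$. The extensions of $\gamma_1$ and $\gamma_2$ need not agree outside $\cO$. Fix a disc $B$ that contains the $1$-neighborhoods of $\cO$ and of the supports of both functions $h$. In the proof of Theorem \ref{uniq}, $\|\cdot\|_r$ is the norm of $L^r(B)$, and constants are independent of the parameters $\tau,w$ introduced below.

For $\tau\ge3$, let $l$ be the convolution of $h$ with a standard nonnegative mollifier of radius $1/\tau$, and put
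\[
\mu=\tanh(l-h).
\]
Since $l-h$ stays in a compact convex subset of the strip $|\Im\zeta|<\pi/2$, we have $|\mu|\le C|l-h|\le C$ and $|1\pm\mu|\ge1/C$. For $\phi_1,\phi_2\in L^2(B)$, consider the equations
\begin{equation}\label{grad}
(\partial u,\db u)=e^{-l}(1+\mu)(\phi_1,\phi_2).
\end{equation}
They imply $\gamma(\partial u,\db u)=e^{l}(1-\mu)(\phi_1,\phi_2)$. So they have a solution $u\in H^1(B)$ with $\dv(\gamma\nabla u)=0$ if and only if
\[
\db\big(e^{-l}(1+\mu)\phi_1\big)=\partial\big(e^{-l}(1+\mu)\phi_2\big),\qquad
\db\big(e^{l}(1-\mu)\phi_1\big)=-\partial\big(e^{l}(1-\mu)\phi_2\big).
\]
Removing the exponentials, then adding and subtracting, we obtain the equivalent system
\begin{equation}\label{sys}
\begin{aligned}
\db\phi_1&=\partial(\mu\phi_2)-\phi_2\,\partial l+\mu\phi_1\,\db l,\\
\partial\phi_2&=\db(\mu\phi_1)-\phi_1\,\db l+\mu\phi_2\,\partial l.
\end{aligned}
\end{equation}
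The low frequencies of $\gamma$ enter (\ref{sys}) as in the Dirac system of \cite{bu}, and the high frequencies as in the Beltrami equation of \cite{ap}. Smoothing the coefficient at a scale tied to the large parameter is a familiar device; see \cite{ppu,cjlt}.

Let $h_j,l_j,\mu_j$ correspond to $\gamma_j$, and set
\begin{equation}\label{eps}
P=\sum_{j=1}^2\big(\tau|\mu_j|+|\nabla l_j|\big),\qquad p=\|P\|_4,\qquad
\varepsilon=\Big(\frac{\log\tau}{\tau}\Big)^{1/2}p+\frac1\tau.
\end{equation}
Then $p\le C\tau\sum_j\omega_4(h_j,1/\tau)$, and hence $\int_3^\infty p^2\tau^{-2}d\tau<\infty$. Since $\int_3^\infty(\tau\log\tau)^{-1}d\tau=\infty$, we have $\varepsilon\to0$ along some sequence $\tau\to\infty$. From now on $\tau$ is a large member of this sequence.

\subsection{Solving the system for large $\tau$}

For $w\in\cO$ and $\lambda=\pm\tau$, we use Bukhgeim's phase
\[
\Phi=\tfrac i2\lambda(z-w)^2,\qquad \rho=\lambda\Re(z-w)^2,\qquad\Phi-\overline\Phi=i\rho.
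\]
We look for $\phi_1=e^{\Phi}a$, $\phi_2=e^{\overline\Phi}b$. With $q=\Phi'\mu-\partial l$ and $\widetilde q=\overline{\Phi'}\mu-\db l$, system (\ref{sys}) becomes
\begin{equation}\label{sys2}
\begin{aligned}
\db a&=\partial(\mu e^{-i\rho}b)+qe^{-i\rho}b+\mu a\,\db l,\\
\partial b&=\db(\mu e^{i\rho}a)+\widetilde qe^{i\rho}a+\mu b\,\partial l.
\end{aligned}
\end{equation}
Let $\cC$ be convolution with $1/(\pi z)$ and let $\cS=\partial\cC$ be the Beurling transform. Let $\overline\cC,\overline\cS$ be the operators with the conjugate kernels. We take $b$ and $y=\mu a$ as the unknowns. Put
\begin{equation}\label{r}
r=\cS(\mu e^{-i\rho}b)+\cC G,\qquad G=qe^{-i\rho}b+y\,\db l.
\end{equation}
Then $a=1+r$ and $b$ solve (\ref{sys2}) in $B$, provided that $b,y\in L^2(B)$ satisfy
\begin{equation}\label{LS}
b=\overline\cS(e^{i\rho}y)+\overline\cC\big(\widetilde qe^{i\rho}(1+r)+\mu b\,\partial l\big),\qquad y=\mu(1+r).
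\end{equation}

\begin{lemma}\label{cgo}
For all $w\in\cO$ outside a set of measure at most $C\varepsilon$, system (\ref{LS}) has a solution with $\|b\|_2+\|y\|_2\le C(\varepsilon/\tau)^{1/2}$.
\end{lemma}

\subsection{Determination of the conductivity}

As in \cite{afr,biy,ltv}, we work in the mean with respect to the center $w$. Let
\[
U_\tau F(w)=\frac\tau\pi\int_\C e^{i\tau\Re(z-w)^2}F(z).
\]
This is the Fourier multiplier with symbol $e^{-i(\xi_1^2-\xi_2^2)/(4\tau)}$. Hence $U_\tau$ is unitary in $L^2(\C)$ and tends strongly to the identity. Put
\[
D_\tau=\mathbf 1_\cO\,(\gamma_1-\gamma_2)\,e^{-l_1-l_2}(1+\mu_1)(1+\mu_2).
\]

\begin{lemma}\label{rec}
If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $|U_\tau D_\tau(w)|\le C\varepsilon$ for all $w\in\cO$ outside a set of measure at most $C\varepsilon$.
\end{lemma}

Theorem \ref{uniq} will follow by letting $\tau\to\infty$.

\subsection{A shell that confines one field}

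We turn to Theorem \ref{nonuniq}; the notation of the preceding three subsections is no longer in force. The overall plan is taken from \cite{oai}. A branching structure forces each solution to be constant on a Cantor set, and the conductivity is then multiplied by the square of a potential whose source lies on that set. The building block of \cite{oai} is three-dimensional, and by \cite{ap} no real planar block can serve the same purpose. Our block is explicit and has to control only one field.

We call a matrix function $\sigma=\gamma A$ an {\it $M$-medium} if $|\gamma|\le M$, $\Re\gamma\ge1/M$, and $A$ is real, symmetric and positive, with $\det A=1$ and $\|A\|\le M$. The factor $A$ will be removed at the end by isothermal coordinates, as in \cite{sy}. Its presence makes the construction of solutions an algebraic matter.

For smooth complex functions $f,g$, let
\[
J(f)=|\partial f|^2-|\db f|^2=\Im(\overline{f_x}f_y),\qquad X=f_x\overline{g_y}-f_y\overline{g_x},
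\]
\[
H=J(f)-J(g),\qquad\Sigma=J(f)+J(g).
\]
The pair $(f,g)$ is {\it admissible} if $H>0$ and $\Im X=\kappa\Sigma$ for a given smooth real function $\kappa$ with $|\kappa|<1$.

\begin{lemma}\label{alg}
Let $(f,g)$ be admissible, $u=f+g$ and $v=-i(f-g)$. Then there are a scalar $\gamma$ with $\Re\gamma>0$ and a real positive symmetric matrix $A$ with $\det A=1$ such that
\begin{equation}\label{flux}
\gamma A\nabla u=(v_y,-v_x).
\end{equation}
In particular, $\dv(\gamma A\nabla u)=0$. Both $\gamma$ and $A$ are given by smooth expressions in $\kappa,\nabla f,\nabla g$, which do not change when $\nabla f,\nabla g$ are multiplied by a common nonzero complex number. If $\kappa=0$ and $\db f=\partial g=0$ at a point, then $\gamma=1$ and $A=I$ there.
\end{lemma}

A conformal change of coordinates multiplies $H,\Sigma,X$ by a common positive factor, preserves $\gamma$, and conjugates $A$ by a rotation. We may therefore work on the cylinder with coordinates $(t,\theta)$, where $z=e^{t+i\theta}$. The next lemma converts a decaying mode into one that decays faster.

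\begin{lemma}\label{step}
There are absolute constants $T,M,C$ with the following property. For all integers $1\le m\le k$ there is an admissible pair on the cylinder $0\le t\le T/m$ which equals $(e^{-k(t+i\theta)},0)$ near the left end and a constant multiple of $(0,e^{-(k+m)(t-i\theta)})$ near the right end. It satisfies
\[
|f|+|g|\le C,\qquad|\nabla f|+|\nabla g|\le Ck,\qquad|g(T/m,\theta)|\le e^{-k/m}.
\]
The corresponding $\gamma A$ is an $M$-medium, with $\gamma=1$ and $A=I$ near both ends, and
\[
|\gamma-1|+|A-I|\le Cm/k,\qquad|\nabla\gamma|+|\nabla A|\le Cm.
\]
\end{lemma}

Infinitely many such steps fit in a cylinder of finite length and bring the solution to zero. Cascades of this kind go back to Pli\'s \cite{pl} and Miller \cite{mi}. For related failures of unique continuation for Beltrami systems with values in $\C^2$, see \cite{ro,cp}.

\begin{lemma}\label{shell}
There are absolute constants $R>10$ and $M$ with the following property. Let $f$ and $\overline g$ be holomorphic in $|z|>2$ and vanish at infinity, and suppose that
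\begin{equation}\label{far}
|f|+|g|\le1,\qquad\big|\lim_{z\to\infty}zf(z)\big|\ge1/10.
\end{equation}
Then there are an $M$-medium $\gamma A$, with $\gamma=1$ and $A=I$ outside $4<|z|<R-1$, and a $C^1$ solution of $\dv(\gamma A\nabla u)=0$ in $|z|>2$, such that $u=f+g$ for $|z|\le4$ and $u=0$ for $|z|\ge R-1$. For each $\alpha<1/2$, the $C^\alpha(\C)$ norms of $\gamma$ and $A$ are bounded by a constant depending only on $\alpha$.
\end{lemma}

\subsection{Nested shells}

Fix $R$ and $M$ from Lemma \ref{shell}. A pair of small opposite sources produces a field to which that lemma applies, whatever the medium near the sources may be.

\begin{lemma}\label{dipole}
There is $\epsilon_0\in(0,1/4)$ with the following property. Let $\sigma$ be an $M$-medium equal to $I$ outside the two discs $|z\mp1|<\epsilon_0$. Let $m_\pm$ be probability measures supported in these discs, with locally bounded logarithmic potentials. Then $\dv(\sigma\nabla W)=m_+-m_-$ has a solution with $\nabla W\in L^2(\C)$ which, in $|z|>2$, equals $f+g$ with $f,g$ as in Lemma \ref{shell}.
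\end{lemma}

Let $r_n=(\epsilon_0/R)^{n^2}$. For finite words $\bj$ in the letters $+,-$, with length $n=|\bj|$, define
\[
z_\emptyset=0,\qquad z_{\bj\pm}=z_\bj\pm r_n,\qquad D_\bj=\{|z-z_\bj|<Rr_n\}.
\]
Since $Rr_{n+1}\le\epsilon_0r_n$, the discs $D_{\bj\pm}$ are disjoint and lie in $|z-z_\bj|<2r_n$. Let $K=\bigcap_n\bigcup_{|\bj|=n}\overline{D_\bj}$. Let $m_\bj$ be the probability measures on $K\cap D_\bj$ determined by $m_\bj=\frac12(m_{\bj+}+m_{\bj-})$. A disc of radius $r_n/2$ meets at most one $D_\bj$ with $|\bj|=n+1$, so its $m_\emptyset$-measure is at most $2^{-n}$. As $\sum n^22^{-n}<\infty$, every $m_\bj$ has a locally bounded logarithmic potential.

\begin{lemma}\label{tree}
There is an $M$-medium $\sigma=\gamma A$ on $\C$ with the following properties.

(i) We have $\gamma=1$ and $A=I$ outside the annuli $4r_n<|z-z_\bj|<(R-1)r_n$, $n=|\bj|$. For each $\alpha<1/2$, the functions $\gamma(z_\bj+r_nz)$ and $A(z_\bj+r_nz)$ are bounded in $C^\alpha(2\le|z|\le R)$ uniformly in $\bj$.

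(ii) For each $\bj$ there is $W_\bj\in H^1(\C)$, supported in $\overline{D_\bj}$, such that
\begin{equation}\label{Wj}
\int\sigma\nabla W_\bj\cdot\nabla\varphi=-\int\varphi\,d(m_{\bj+}-m_{\bj-})
\end{equation}
for all continuous $\varphi\in H^1_{loc}$.

(iii) The function $W_\emptyset$ is bounded.
\end{lemma}

\section{Proofs}\label{proofs}

\subsection{Preliminary results}

In this subsection and the next three we use the notation (\ref{eps}) and write $L=\log\tau$. Thus
\begin{equation}\label{sizes}
\|\mu\|_4\le p/\tau,\qquad Lp^2\le\varepsilon^2\tau,\qquad|q|+|\widetilde q|\le CP.
\end{equation}
For $\cA\in\{\cC,\overline\cC\}$, write $\cA=\cA_0+\cA_1$, where the kernel of $\cA_1$ is the restriction of that of $\cA$ to $|z|<1/\tau$. For $F$ supported in $B$, the Hardy--Littlewood--Sobolev and Young inequalities give
\begin{equation}\label{young}
\begin{gathered}
\|\cA F\|_4+\|\cA_0F\|_4\le C\|F\|_{4/3},\qquad\|\cA_0F\|_2\le CL^{1/2}\|F\|_1,\\
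\|\cA_1F\|_2\le C\tau^{-1/2}\|F\|_{4/3},\qquad\|\cA_1F\|_r\le C\tau^{-1}\|F\|_r\quad(1\le r\le\infty).
\end{gathered}
\end{equation}
We also use that $\cS$ is bounded in $L^{4/3}$ and $L^2$, and that $\overline\cS\cS=I$.

\begin{lemma}\label{avg}
Let $\cA,\cA'\in\{\cC,\overline\cC\}$, and let $(V,V')$ be either $(\mathbf 1_B,P)$ or $(P,\mathbf 1_B)$. Let $F=F_0+\overline wF_1$, where $F_0,F_1$ are independent of $w$ and $|F_0|+|F_1|\le CV'$. Then
\[
\int_\cO\|V\cA(Fe^{i\rho})\|_2^2\,dw\le C\varepsilon^2/\tau,\qquad
\int_\cO\|V\cA Fe^{i\rho}\cA'P\|^2_{L^2(B)\to L^2(B)}\,dw\le C\varepsilon^4.
\]
\end{lemma}

{\bf Proof.} By Plancherel's theorem, for every bounded $Z$ independent of $w$,
\begin{equation}\label{planch}
\int_\cO\Big|\int_BZFe^{i\rho}\Big|^2dw\le C\tau^{-2}\int_B|Z|^2V'^2.
\end{equation}
Let $k(z)=|z|^{-2}$ for $1/\tau\le|z|\le\operatorname{diam}B$, and $k=0$ otherwise, so that $\|k\|_{L^1}\le CL$. Apply (\ref{planch}) with $Z$ equal to the kernel of $\cA_0$. This gives
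\[
\int_\cO\|V\cA_0(Fe^{i\rho})\|_2^2\,dw\le C\tau^{-2}\int V^2\,(k*V'^2)\le C\tau^{-2}Lp^2.
\]
Next apply it with $Z$ equal to the product of the kernels of $\cA_0$ and $\cA_0'$. For the Hilbert--Schmidt norm we get, in both cases,
\[
\int_\cO\|V\cA_0Fe^{i\rho}\cA_0'P\|^2_{HS}\,dw\le C\tau^{-2}\int V'^2\,(k*V^2)(k*P^2)\le C\tau^{-2}L^2p^4.
\]

The remaining terms are estimated for each $w$ separately. By (\ref{young}) and H\"older's inequality,
\begin{align*}
\|V\cA_1Fe^{i\rho}\|_{L^4\to L^2}&\le Cp/\tau,&\|\cA'P\|_{L^2\to L^4}&\le Cp,\\
\|V\cA_0Fe^{i\rho}\|_{L^{4/3}\to L^2}&\le CL^{1/2}p,&\|\cA_1'P\|_{L^2\to L^{4/3}}&\le Cp/\tau.
\end{align*}
Hence $\|V\cA_1(Fe^{i\rho})\|_2\le Cp/\tau$, and the operators $V\cA_1Fe^{i\rho}\cA'P$ and $V\cA_0Fe^{i\rho}\cA_1'P$ have norms at most $CL^{1/2}p^2/\tau$ in $L^2(B)$. Now use (\ref{sizes}). \qed

\begin{lemma}\label{bmo}
The function $\nu=\mu e^{i\rho}$ satisfies $\|\nu\|_{BMO}\to0$ as $\tau\to\infty$, uniformly in $w\in\cO$.
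\end{lemma}

{\bf Proof.} Let $Q$ be a disc of radius $d$ that meets the support of $\mu$. If $d\ge\varepsilon/\tau$, the mean of $|\nu|$ over $Q$ is at most $Cd^{-1/2}\|\mu\|_4\le C\varepsilon^{1/2}$. If $d<\varepsilon/\tau$, then $l$ and $\rho$ vary by at most $C\varepsilon$ on $Q$, because their gradients are $O(\tau)$. The mean oscillation of $h$ on $Q$ is at most $Cd^{-1/2}\omega_4(h,2d)$. This tends to zero with $d$, since $\omega_4(h,t)^2/(2t)\le\int_t^{2t}\omega_4(h,s)^2s^{-2}ds$. Finally, $\nu$ is a Lipschitz function of $l-h$ and $\rho$. \qed

\subsection{Proof of Lemma \ref{cgo}}

Write (\ref{LS}) as the equation
\[
(I-\mathcal T-\mathcal K)(b,y)=\big(\overline\cC(\widetilde qe^{i\rho}),\mu\big)
\]
in $L^2(B)\times L^2(B)$, where
\begin{align*}
\mathcal T(b,y)&=\big(\overline\cS(e^{i\rho}y),\ \mu\,\cS(\mu e^{-i\rho}b)\big),\\
\mathcal K(b,y)&=\big(\overline\cC(\widetilde qe^{i\rho}\cC G)+\overline\cC F,\ \mu\,\cC G\big),\qquad
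F=\widetilde qe^{i\rho}\cS(\mu e^{-i\rho}b)+\mu b\,\partial l.
\end{align*}

The function $\mu$ need not be small in $L^\infty$, so we invert $I-\mathcal T$ by the commutator argument of Iwaniec \cite{iw}. Eliminating $y$ leaves the following operator acting on $b\in L^2(B)$:
\[
I-\overline\cS\,\nu\,\cS\,\mu e^{-i\rho}=(1-\mu^2)-[\overline\cS,\nu]\,\cS\,\mu e^{-i\rho}.
\]
The theorem of Coifman, Rochberg and Weiss \cite{crw} gives $\|[\overline\cS,\nu]\|_{L^2\to L^2}\le C\|\nu\|_{BMO}$. Since $|1-\mu^2|\ge1/C$, Lemma \ref{bmo} shows that $\|(I-\mathcal T)^{-1}\|\le C$ for large $\tau$ and all $w\in\cO$.

By Lemma \ref{avg} with $\widetilde q$ in the role of $F$, and by Chebyshev's inequality, outside a set of $w$ of measure at most $C\varepsilon$ we have
\begin{equation}\label{good}
\|\overline\cC(\widetilde qe^{i\rho})\|_2\le(\varepsilon/\tau)^{1/2},\qquad
\|\overline\cC\,\widetilde qe^{i\rho}\,\cC P\|_{L^2\to L^2}\le\varepsilon.
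\end{equation}
Fix such a $w$. We can write $G=Pg$ with $|g|\le C(|b|+|y|)$. Therefore
\[
\|\overline\cC(\widetilde qe^{i\rho}\cC G)\|_2\le\varepsilon\|g\|_2,\qquad
\|\mu\,\cC G\|_2\le C\|\mu\|_4\,p\,\|g\|_2\le C\varepsilon^2\|g\|_2.
\]
The boundedness of $\cS$ in $L^{4/3}$ and in $L^2$ gives, respectively, $\|F\|_1\le C\tau^{-1}p^2\|b\|_2$ and $\|F\|_{4/3}\le Cp\|b\|_2$. By (\ref{young}),
\[
\|\overline\cC F\|_2\le C\big(L^{1/2}\tau^{-1}p^2+\tau^{-1/2}p\big)\|b\|_2\le C\varepsilon\|b\|_2.
\]
Thus $\|\mathcal K\|\le C\varepsilon$, and $I-\mathcal T-\mathcal K$ has a uniformly bounded inverse for large $\tau$. The estimate of the lemma follows from (\ref{good}) and from $\|\mu\|_2\le C\varepsilon\tau^{-1/2}$. \qed

\subsection{Proof of Lemma \ref{rec}}

Let $u_1$ be the solution given by (\ref{grad}) and Lemma \ref{cgo} for the conductivity $\gamma_1$ and $\lambda=\tau$. Let $u_2$ be the one for $\overline{\gamma_2}$ and $\lambda=-\tau$. Then $\overline{u_2}$ solves the equation with $\gamma_2$. The equality $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$ and the symmetry of these maps give
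\[
0=\int_\cO(\gamma_1-\gamma_2)\nabla u_1\cdot\nabla\overline{u_2}
=2\int_\cO(\gamma_1-\gamma_2)\big(\partial u_1\,\overline{\partial u_2}+\db u_1\,\overline{\db u_2}\big).
\]
With $\rho=\tau\Re(z-w)^2$, this reads
\begin{equation}\label{ident}
-\frac\pi\tau\,U_\tau D_\tau(w)=\int D_\tau e^{i\rho}\big(r_1+\overline{r_2}+r_1\overline{r_2}\big)+\int D_\tau e^{-i\rho}\,b_1\overline{b_2}.
\end{equation}
Put $\delta=(\varepsilon/\tau)^{1/2}$. By (\ref{r}) and Lemma \ref{cgo}, we have $r_j=s_j+\cC(Pg_j)$, where
\[
\|b_j\|_2+\|g_j\|_2+\|s_j\|_2\le C\delta,\qquad\|s_j\|_{4/3}\le Cp\delta/\tau,\qquad\|\cC(Pg_j)\|_4\le Cp\delta.
\]
The function $D_\tau$ is uniformly bounded, $p/\tau\le\delta$, and $p^2/\tau\le1$. Hence the term with $b_1\overline{b_2}$, and every term of (\ref{ident}) that contains $s_1$ or $s_2$, is $O(\delta^2)$.

Three terms remain. After transposing the Cauchy transforms, they are, up to sign,
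\[
\int g_1\,P\,\cC(D_\tau e^{i\rho}),\qquad
\int\overline{g_2}\,P\,\overline\cC(D_\tau e^{i\rho}),\qquad
\int\overline{g_2}\,P\,\overline\cC\big(D_\tau e^{i\rho}\,\cC(Pg_1)\big).
\]
Apply Lemma \ref{avg} with $(V,V')=(P,\mathbf 1_B)$ and $F=D_\tau$. Outside a further set of $w$ of measure at most $C\varepsilon$, the functions $P\cC(D_\tau e^{i\rho})$ and $P\overline\cC(D_\tau e^{i\rho})$ have $L^2$ norms at most $\delta$, and the operator $P\overline\cC D_\tau e^{i\rho}\cC P$ has norm at most one. So these three terms are $O(\delta^2)$ too. Since $\tau\delta^2=\varepsilon$, the lemma follows. \qed

\subsection{Proof of Theorem \ref{uniq}}

As $\tau\to\infty$, we have $l_j\to h_j$ and $\mu_j\to0$ boundedly and in $L^2$. Hence $D_\tau$, and with it $U_\tau D_\tau$, converges in $L^2(\C)$ to $\mathbf 1_\cO(\gamma_1-\gamma_2)e^{-h_1-h_2}$. By Lemma \ref{rec}, $U_\tau D_\tau\to0$ in measure on $\cO$. Thus $\gamma_1=\gamma_2$. \qed

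\subsection{Proof of Lemma \ref{alg}}

Direct expansion gives
\[
J(u)=\Sigma-\Im X=(1-\kappa)\Sigma,\qquad J(v)=\Sigma+\Im X=(1+\kappa)\Sigma,
\]
\[
(v_y,-v_x)\cdot\overline{\nabla u}=2(H+i\Re X).
\]
Define
\[
\gamma=\Big(\frac{1+\kappa}{1-\kappa}\Big)^{1/2}\frac{H+i\Re X}{|H+i\Re X|},\qquad E=\nabla u,\qquad Y=\gamma^{-1}(v_y,-v_x).
\]
Then $\Re\gamma>0$. Writing $E=E'+iE''$ and $Y=Y'+iY''$ with real vectors, we have
\begin{equation}\label{EY}
Y\cdot\overline E>0,\qquad\det(Y',Y'')=|\gamma|^{-2}J(v)=J(u)=\det(E',E'').
\end{equation}

We claim that $Y=AE$ for a real positive symmetric $A$ with $\det A=1$. If $E',E''$ are independent, define $A$ by $AE'=Y'$ and $AE''=Y''$. By (\ref{EY}) it has determinant one. It is symmetric because $\Im(Y\cdot\overline E)=0$, and then it is positive because $Y\cdot\overline E>0$.

If $E',E''$ are dependent, multiply $E$ and $Y$ by a common unimodular number so that $E''=0$. Then $Y'\cdot E'>0$, $Y''\cdot E'=0$, and $Y''$ is parallel to $Y'$. Hence $Y''=0$. In an orthonormal basis whose first vector is a multiple of $E'$, the equation $AE'=Y'$ prescribes the first column of $A$, with a positive first entry. Symmetry and $\det A=1$ determine the rest. This proves the claim and (\ref{flux}).

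A symmetric $A$ with $\det A=1$ satisfies $(A\xi\cdot\xi)A=A\xi\otimes A\xi+\xi^\perp\otimes\xi^\perp$ for real $\xi$. Adding these identities for $\xi=E'$ and $\xi=E''$, we find in both cases
\[
A=\frac{\Re\big(Y\otimes\overline Y+E^\perp\otimes\overline{E^\perp}\big)}{Y\cdot\overline E}.
\]
The formulas for $\gamma$ and $A$ have the stated smoothness and invariance. If $\kappa=0$ and $\db f=\partial g=0$, then $X=0$, $\gamma=1$ and $Y=E$, so $A=I$. \qed

\subsection{Proof of Lemma \ref{step}}

Put
\[
\epsilon=m/k,\qquad s=mt,\qquad\phi=(2k+m)\theta,\qquad c=\frac{3\epsilon}{8+\epsilon},\qquad f_0=e^{-k(t+i\theta)}.
\]
We work on $-2N\le s\le3N$, where $N$ is a large absolute constant, and translate and normalize at the end. Choose smooth functions $\chi_j(s)\in[0,1]$, with derivatives $O(1/N)$, such that:
\begin{itemize}
\item $\chi_1=1$ for $s\le N$, and $\chi_1=0$ for $s\ge2N$;
\item $\chi_2=0$ near $-2N$, and $\chi_2=1$ for $s\ge-N$;
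\item $\chi_3=1$ for $s\le2N$, and $\chi_3=0$ near $3N$.
\end{itemize}
Choose also a smooth $\eta(s)$ with $\eta=s/2$ for $s\le2N$, with $-1\le\eta'\le1/2$, and with $\eta'=-1$ near $3N$. Set
\[
f=\chi_1f_0,\qquad g=\chi_2e^{\eta}\big(e^{i\phi}+c\chi_3e^{-i\phi}\big)f_0.
\]
This pair has the required form near both ends.

For a function $F(s,\phi)$, we have
\begin{equation}\label{norm}
\nabla(Ff_0)=kf_0\,\big(\epsilon F_s-F,\ (2+\epsilon)F_\phi-iF\big).
\end{equation}
By Lemma \ref{alg}, we may drop the common factor $kf_0$ from both gradients, and we do so. The gradients then become smooth functions of $s,\phi,\epsilon$. We check admissibility for all real $\epsilon\in[0,1]$.

For $s\ge-N$, with $\widetilde c=c\chi_3$ and $\zeta=e^{-2i\phi}$,
\[
\nabla g=e^{\eta+i\phi}\Big(-(1-\epsilon\eta')(1+\widetilde c\zeta)+\epsilon c\chi_3'\zeta,\ \ i\big(1+\epsilon-(3+\epsilon)\widetilde c\zeta\big)\Big).
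\]
Hence
\[
J(g)=-e^{2\eta}\Big[(1-\epsilon\eta')\big(1+\epsilon-(3+\epsilon)\widetilde c^{\,2}-2\widetilde c\cos2\phi\big)+O(1/N)\Big].
\]
We have $1-\epsilon\eta'\ge1/2$, $2\widetilde c\le\epsilon$ and $(3+\epsilon)\widetilde c^{\,2}\le4/9$. For large $N$ this gives
\begin{equation}\label{Jg}
J(g)\le-e^{2\eta}/5,\qquad s\ge-N.
\end{equation}

On $|s|\le N$ we have $\nabla f=(-1,-i)$ and $J(f)=1$, so $H>0$. The function $\Sigma$ changes sign here, and the choice of $c$ makes this harmless:
\[
X=-\overline{g_\theta}+i\overline{g_t}
=ie^{s/2}\Big(\frac{3\epsilon}2e^{-i\phi}-c\,\frac{8+\epsilon}2e^{i\phi}\Big)=3\epsilon e^{s/2}\sin\phi.
\]
Thus $X$ is real, and we take $\kappa=0$ on this interval.

For $s\le-N$, we have $J(f)=1$ and $|\nabla g|\le Ce^{-N/2}$. For $N\le s\le2N$, we have $|\nabla f|\le C$, $|\nabla g|\le Ce^{s/2}$, and (\ref{Jg}). For $s\ge2N$, we have $f=0$ and (\ref{Jg}). In all three regions, if $N$ is large, $H>0$, $\Sigma\ne0$ and $|X|\le|\Sigma|/2$. There we take $\kappa=\Im X/\Sigma$. The resulting $\kappa$ is smooth, because $\Im X$ is smooth and vanishes for $|s|\le N$. Now fix $N$ and put $T=5N$.

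By Lemma \ref{alg}, $\gamma$ and $A$ are smooth functions of $(s,\phi,\epsilon)$ on the compact set $[-2N,3N]\times(\mathbb R/2\pi\mathbb Z)\times[0,1]$. So $\gamma A$ is an $M$-medium for an absolute $M$. At $\epsilon=0$, the gradients of $f$ and $g$ are multiples of $(1,i)$ and $(1,-i)$, and $\kappa=0$. Hence $\gamma=1$ and $A=I$ at $\epsilon=0$. It follows that $\gamma-1$, $A-I$, and their first derivatives in $s,\phi$ are $O(\epsilon)$. Their derivatives in $t,\theta$ are therefore $O(\epsilon k)=O(m)$.

Finally, translate in $t$ and multiply the pair by a positive constant so that $|f|=1$ at the left end. The bounds on $f,g$ and their gradients follow from (\ref{norm}). At the right end, $|g|\le e^{-5N/\epsilon+3N/2}\le e^{-1/\epsilon}$. \qed

\subsection{Proof of Lemma \ref{shell}}

We change the pair $(f,g)$ in three successive annuli. Let $\chi$ be a smooth function equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. All constants below are independent of $f,g$.

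{\it Removing $g$.} By (\ref{far}) and Cauchy's estimates, $\zeta=f(z)$ maps a neighborhood of infinity, contained in $|z|>4$, conformally onto a disc $|\zeta|<r_*$ of absolute radius. Moreover, $|\zeta|$ is comparable to $1/|z|$ and $|f'|$ to $1/|z|^2$ there. In this coordinate $\overline g$ is holomorphic, bounded by one, and zero at the origin. Put $\psi_0=2\Im\int_0^\zeta\overline g\,d\zeta$. This function is real and harmonic, and $\overline g=i\partial_\zeta\psi_0$. Also, $|\psi_0|+|\zeta||\nabla\psi_0|\le C|\zeta|^2$ for $|\zeta|\le r_*/2$.

Replace $g$ by the function defined by
\[
\overline g=i\partial_\zeta\psi,\qquad\psi=\chi\big(N^{-1}\log(r_*/|\zeta|)\big)\,\psi_0.
\]
Since $f=\zeta$, in this coordinate
\[
X=2\psi_{\zeta\overline\zeta},\qquad H=1+|\psi_{\zeta\zeta}|^2-\psi_{\zeta\overline\zeta}^2,\qquad|\psi_{\zeta\overline\zeta}|\le C/N.
\]
For a large absolute $N$, we have $H\ge1/2$, and $X$ is real. So the pair is admissible with $\kappa=0$. It equals $(f,0)$ for $|\zeta|\le r_*e^{-2N}$.

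{\it Simplifying $f$.} Let $c_1=\lim zf(z)$. Replace $f$ by $c_1/z+\chi(|z|/R_1)(f-c_1/z)$, where $R_1$ is a large absolute constant. For $|z|\ge R_1$ the gradient of the second term is $O(|z|^{-3})$, so $J(f)\ge|z|^{-4}/C$. The pair $(f,0)$ is again admissible with $\kappa=0$.

In these first two annuli, $H$ is bounded below and the derivatives of the pair are bounded above. So the medium has uniform ellipticity and $C^1$ bounds. For $|z|\ge2R_1$ the pair is $(c_1e^{-(t+i\theta)},0)$.

{\it The cascade.} Let
\[
k_1=1,\qquad m_n=\big\lceil k_n^{1/2}\log(1+k_n)\big\rceil,\qquad k_{n+1}=k_n+m_n.
\]
Then $1\le m_n\le k_n$, and
\[
\sum_n\frac1{m_n}\le\sum_n\frac{k_{n+1}-k_n}{k_n\log^2(1+k_n)}\le C\int_1^\infty\frac{dk}{k\log^2(1+k)}<\infty.
\]
Starting at $|z|=3R_1$, place the cylinders of Lemma \ref{step} with parameters $(k_n,m_n)$ one after another. For even $n$, use $(\overline g,\overline f)$ and $\overline\gamma A$ in place of $(f,g)$ and $\gamma A$. This conjugates $u$ and $v$, and so preserves (\ref{flux}). After multiplication by constants, consecutive pairs are equal to the same pure mode near their common end. The cylinders accumulate at a circle of absolute radius, which we call $R-1$. Beyond it, put $f=g=0$, $\gamma=1$, $A=I$.

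The amplitude at the start of the $(n+1)$-st cylinder is at most $Ce^{-k_n/m_n}$, and $k_{n+1}e^{-k_n/m_n}\to0$. Hence $f$, $g$ and their gradients tend to zero at the limit circle. Thus $u,v\in C^1$, relation (\ref{flux}) holds in all of $|z|>2$, and $\dv(\gamma A\nabla u)=0$ there.

On the $n$-th cylinder, the $C^\alpha$ seminorms of $\gamma$ and $A$ are at most
\[
C(m_n/k_n)^{1-\alpha}m_n^\alpha=Cm_nk_n^{\alpha-1},
\]
which is bounded in $n$ when $\alpha<1/2$. Since $\gamma=1$ and $A=I$ at the ends of each cylinder and beyond the limit circle, the H\"older bounds are global. \qed

\subsection{Proof of Lemma \ref{dipole}}

We use the perturbation argument of Meyers \cite{me}. Let $\Gamma=\frac1{2\pi}\log|z|$ and $F_0=\nabla\Gamma*(m_+-m_-)$. The measures have finite logarithmic energy and equal mass, so $F_0\in L^2(\C)$. Also, $\|F_0\|_{L^r}\le C_r$ for $1<r<2$, because $|z|^{-1}\in L^r_{loc}$ and $F_0=O(|z|^{-2})$ at infinity.

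Let $\Pi=\nabla\Delta^{-1}\dv$ be the orthogonal projection onto gradients in $L^2$. There are $a>0$ and $k<1$, depending only on $M$, such that $\|I-a\sigma\|_{L^\infty}\le k$. By interpolation, we can fix $r\in(1,2)$ with $k\|\Pi\|_{L^r\to L^r}<1$. The series
\[
\nabla W=a\sum_{n\ge0}\big(\Pi(I-a\sigma)\big)^nF_0
\]
then converges in $L^2$ and in $L^r$, and $\|\nabla W\|_{L^r}\le C(M)$. Its sum is a gradient and satisfies $\Pi(\sigma\nabla W)=F_0$. Hence $\dv(\sigma\nabla W)=m_+-m_-$.

The field $Y=(\sigma-I)\nabla W$ is supported in the two small discs, so $\|Y\|_{L^1}\le C(M)\epsilon_0^{2-2/r}$. We have $\nabla W=F_0-\Pi Y$. With a suitable choice of the additive constant,
\[
W=\Gamma*(m_+-m_-)-\partial_x\Gamma*Y_1-\partial_y\Gamma*Y_2.
\]
Splitting the kernels into holomorphic and antiholomorphic parts gives $W=f+g$ in $|z|>2$. Here $f,\overline g$ are holomorphic and vanish at infinity. As $\epsilon_0\to0$, both converge to $\frac1{4\pi}\log\frac{z-1}{z+1}$, uniformly in $|z|\ge2$ and uniformly in $\sigma,m_\pm$. This limit is bounded by $\frac{\log3}{4\pi}<\frac1{10}$ and is asymptotic to $-\frac1{2\pi z}$. So (\ref{far}) holds for small $\epsilon_0$. \qed

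\subsection{Proof of Lemma \ref{tree}}

Fix $n_0$. We first build a medium $\sigma^{n_0}$ with shells only for $|\bj|<n_0$, starting from the identity and working from the longest words to the empty word.

Suppose the medium has been defined in $D_{\bj+}\cup D_{\bj-}$. Extend it temporarily by $I$, and pass to the variable $(z-z_\bj)/r_n$, $n=|\bj|$. Lemma \ref{dipole} gives a solution $W$ with source $m_{\bj+}-m_{\bj-}$. Apply Lemma \ref{shell} to its exterior field, and insert the resulting shell in $D_\bj$. Keep $W$ inside the circle of radius $4$ and continue it outside by the solution $u$ of that lemma. We obtain $W_\bj^{n_0}\in H^1$, supported in $\overline{D_\bj}$, with the same source. Later steps do not alter the medium in $D_\bj$. Therefore
\begin{equation}\label{finite}
\dv(\sigma^{n_0}\nabla W_\bj^{n_0})=m_{\bj+}-m_{\bj-}\quad\text{in }\C,\qquad|\bj|<n_0.
\end{equation}
The constant $M$ is the same at every step.

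For fixed $\bj$, the source in (\ref{finite}) belongs to $H^{-1}$. By coercivity, $W_\bj^{n_0}$ is bounded in $H^1$ uniformly in $n_0$. The H\"older bounds of Lemma \ref{shell} are uniform too. By a diagonal argument, there is a sequence $n_0\to\infty$ along which the factors $\gamma$ and $A$ converge uniformly on each shell, and each $W_\bj^{n_0}$ converges weakly in $H^1$. The media then converge boundedly and pointwise, so we can pass to the limit in (\ref{finite}). This gives (i), and (\ref{Wj}) for smooth $\varphi$. Mollification extends (\ref{Wj}) to continuous $\varphi\in H^1_{loc}$.

For (iii), regard the complex equation as a real strongly elliptic system with bounded measurable coefficients in a disc containing $\overline{D_\emptyset}$. Such a planar system has a Dirichlet Green matrix bounded by $C(1+\log^+|z-z'|^{-1})$; see \cite{dm,dk}. Mollify the source $m_+-m_-$. The corresponding solutions of the Dirichlet problem are uniformly bounded, since the logarithmic potentials of $m_\pm$ are bounded in the disc. The mollified sources converge in $H^{-1}$, so these solutions converge to $W_\emptyset$ in $H^1$. Hence $W_\emptyset\in L^\infty$. \qed

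\subsection{Proof of Theorem \ref{nonuniq}}

{\it Removing the anisotropy.} Let $\sigma=\gamma A$ be given by Lemma \ref{tree}. By the measurable Riemann mapping theorem \cite[Chapter 5]{aim}, there is a quasiconformal homeomorphism $\Psi$ of $\C$ with $D\Psi\,A\,D\Psi^t=(\det D\Psi)I$ almost everywhere. Composing it with a similarity, we may assume that $\Psi(\overline{D_\emptyset})\subset\cO$. Put $\gamma_0=\gamma\circ\Psi^{-1}$. Composition with $\Psi$ or its inverse preserves $H^1_{loc}$, and it carries the bilinear form of $\sigma$ to that of the scalar conductivity $\gamma_0$. Transport $K$, $m_\bj$ and $W_\bj$ by $\Psi$, keeping their names. Then (\ref{Wj}) holds with $\gamma_0$ in place of $\sigma$, and every $W_\bj$ has compact support in $\cO$.

The function $W_\emptyset$ is bounded, and it is not zero because its source is not zero. Let $W$ be a nonzero multiple of it, so small that
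\[
\gamma_\beta=\varrho^2\gamma_0,\qquad\varrho=1+\beta W,
\]
is a conductivity and $|\beta W|\le1/2$ for all $|\beta|<1$. These conductivities are pairwise distinct and equal one near $\partial\cO$.

{\it Equality of the boundary maps.} This step follows \cite{oai}. Let $u\in H^1(\cO)$ solve $\dv(\gamma_0\nabla u)=0$. Weak solutions of planar strongly elliptic systems with bounded measurable coefficients are continuous in the interior \cite{mo}. Test the equation for $u$ with $W_\bj$ and use (\ref{Wj}). This gives $\int u\,dm_{\bj+}=\int u\,dm_{\bj-}$ for every $\bj$. Since $m_\bj=\frac12(m_{\bj+}+m_{\bj-})$, all the averages $\int u\,dm_\bj$ have a common value $u_*$. The supports of the $m_\bj$ shrink to the points of $K$, so $u=u_*$ on $K$.

Put $\widetilde u=u_*+(u-u_*)/\varrho$. This function belongs to $H^1(\cO)$ and equals $u$ near $\partial\cO$. Moreover, $\gamma_\beta\nabla\widetilde u=\gamma_0\big(\varrho\nabla u-(u-u_*)\nabla\varrho\big)$. For $\varphi\in C^\infty(\overline\cO)$ we obtain
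\begin{align*}
\int_\cO\gamma_\beta\nabla\widetilde u\cdot\nabla\varphi
&=\int_\cO\gamma_0\nabla u\cdot\nabla(\varrho\varphi)-\beta\int_\cO\gamma_0\nabla W\cdot\nabla\big((u-u_*)\varphi\big)\\
&=\int_\cO\gamma_0\nabla u\cdot\nabla\varphi.
\end{align*}
Indeed, $W\varphi\in H^1_0(\cO)$, and the integral containing $\nabla W$ vanishes by (\ref{Wj}), because $(u-u_*)\varphi=0$ on $K$. Thus $\widetilde u$ solves the equation with $\gamma_\beta$ and has the same boundary voltage and current as $u$. Hence $\Lambda_{\gamma_\beta}=\Lambda_{\gamma_0}$.

{\it Regularity.} With $n=|\bj|$, let
\[
d_\bj=|\Psi(z_\bj+r_n)-\Psi(z_\bj)|,\qquad
\Psi_\bj(z)=\frac{\Psi(z_\bj+r_nz)-\Psi(z_\bj)}{d_\bj}.
\]
Quasiconformal maps are locally H\"older continuous, so $d_\bj\le Cr_n^\vartheta$ for some $\vartheta>0$. The maps $\Psi_\bj$ have uniformly bounded distortion and satisfy $\Psi_\bj(0)=0$, $|\Psi_\bj(1)|=1$. They therefore lie in a compact family of quasiconformal homeomorphisms \cite[Chapter 3]{aim}.

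By Lemma \ref{tree}(i), their Beltrami coefficients are bounded in $C^{1/4}$ on $2<|z|<R$. Solutions of a Beltrami equation with a H\"older coefficient satisfy interior Schauder estimates, and homeomorphic solutions have nonvanishing Jacobian \cite[Chapter 15]{aim}. Hence the $\Psi_\bj$ are precompact in $C^1$ on $3\le|z|\le R-\frac12$, and every limit is a diffeomorphism there. So they are uniformly bi-Lipschitz on this annulus. Using Lemma \ref{tree}(i) again, we get
\[
\gamma_0-1=\sum_\bj F_\bj\Big(\frac{z-\Psi(z_\bj)}{d_\bj}\Big),
\]
where the $F_\bj$ are supported in a fixed disc and are bounded in $C^s(\C)$ for each $s<1/2$.

Let $1\le p<\infty$ and $0<s<\min(1/2,2/p)$. By scaling,
\[
\omega_p(\gamma_0,t)\le Ct^s\sum_\bj d_\bj^{\,2/p-s}\le Ct^s\sum_n2^nr_n^{\vartheta(2/p-s)}\le Ct^s.
\]
Since $W\in H^1\cap L^\infty$ has compact support, $\omega_p(W,t)\le Ct^{\min(1,2/p)}$ for $t\le1$. The factors of $\gamma_\beta$ are bounded, so $\omega_p(\gamma_\beta,t)\le Ct^s$ for $t\le1$. The range of $s$ is open. Hence $\gamma_\beta-1\in W^{s,p}(\C)$ throughout this range, and $\gamma_\beta-1\in B^s_{4,2}(\C)$ for all $s<1/2$. \qed

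\end{document}
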